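\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rae}{\RR_{\mathrm{an},\exp}}
\newcommand{\Rh}{\RR_{\mathrm{hol}}}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\title{Exact stationary phase and preparation of holonomic functions}
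\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a single o-minimal expansion of the real field in which every holonomic function of several complex variables is definable up to its oscillation. On any globally subanalytic set avoiding the singular locus, such a function is a finite sum
\[
\sum_j a_j e^{i\varphi_j}
\]
with definable amplitudes $a_j$ and real constructible phases $\varphi_j$. Nothing is assumed about the irregularity, the exponents or the Stokes matrices. It follows that oscillatory integrals with semialgebraic data, in any dimension and with any number of parameters, have a stationary phase formula with no error term. This conclusion fails for subanalytic data.
\end{abstract}

\maketitle

\section*{Introduction}

A function is holonomic if it is a component of a solution of an integrable linear differential system with rational coefficients. Most classical special functions are of this kind, and so are periods, exponential periods, and Fourier transforms of semialgebraic functions. They may oscillate, so they need not be definable in any o-minimal structure. We show that finitely many elementary oscillating factors are the only obstruction.

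Integrals without oscillation are well understood. Comte, Lion and Rolin \cite{CLR} proved that parameterized integrals of subanalytic functions are constructible, and hence definable in $\Rae$. Cluckers and Miller \cite{CM1} gave a multivariate preparation theorem for constructible functions, which they devised in order to bound oscillatory integrals \cite{CM2}. With Comte, Rolin and Servi, they later described a class that contains these oscillatory integrals and is stable under integration \cite{CCMRS}. The generators of that class are themselves oscillatory integrals, so the description does not give the finiteness properties that come with o-minimality. To have those, one wants to write the integral exactly as a finite sum of pure oscillations with tame amplitudes.

The same question arises for differential systems. With regular singularities only powers and logarithms occur, and this underlies the definability of period maps \cite{BKT} and the results of \cite{BM}. At an irregular singularity the amplitudes are sums of divergent series. Van den Dries and Speissegger \cite{DS} showed that such sums are o-minimal along nonsingular rays, and Padgett and Speissegger \cite{PS} studied the complex domains on which they remain definable in that structure. Rolin, Sanz and Sch\"afke \cite{RSS} treated certain real solutions along a singular ray, under hypotheses on the Stokes multipliers.

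The difficulty is to cover a full neighborhood of the singular directions. The two Borel sums of $\sum n!\,z^{-n-1}$ differ by $2\pi i e^{-z}$, so one must pass from one to the other at bounded distance from the real axis. When the difference is $z^\alpha e^{-z}$ with $\alpha\notin\RR$, the passage must follow a logarithmic curve. In several variables there are many such hypersurfaces, belonging to different levels. Moreover, o-minimality concerns all systems of equations in the amplitudes at once, and these systems can cancel every power and expose the exponentially small terms.

Our idea is to write each amplitude in two ways, one involving only positive frequencies and the other only negative frequencies. We then prove that a real function built from positive frequencies cannot oscillate, even after implicit functions are substituted into it. This use of the Phragm\'en--Lindel\"of principle descends from the work of Ilyashenko \cite{Ily} and \'Ecalle \cite{Eca} on Dulac's problem. The scheme of Sections \ref{s:rays}--\ref{s:mono} is modeled on the manuscript \cite{OAI} on limit cycles, which uses a flag of large scales, complex paths through it, trees of lateral expansions, and elimination of bounded variables. We use none of its theorems, and prove the version that we need. As in \cite{CKP}, the last step is a criterion of Lion \cite{Lion}. Our results do not settle van den Dries's question \cite{FOM} about volumes of arbitrary families definable in $\Rae$.

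\section{The Main Results}\label{s:main}

\begin{notation}
``Subanalytic'' means globally subanalytic. A function is \emph{constructible} if it is a sum of products of subanalytic functions and logarithms of positive subanalytic functions. We identify $\CC$ with $\RR^2$.

A \emph{rational system} is a system $dY=\Omega Y$, where $\Omega$ is a $p\times p$ matrix of rational $1$-forms on $\CC^n$ with $d\Omega=\Omega\wedge\Omega$. Its polar hypersurface is $Z(\Omega)$. A \emph{solution on} $X\subset\CC^n\setminus Z(\Omega)$ is a map $X\to\CC^p$ that is locally the restriction of a holomorphic solution.
\end{notation}

\begin{theorem}[Preparation of Holonomic Functions]\label{thm:hol}
There is an o-minimal expansion $\Rh$ of $\Rae$ with the following property. For every rational system of rank $p$ there are real constructible functions $\varphi_1,\dots,\varphi_p$ on $\CC^n\setminus Z(\Omega)$, and a finite partition of this set into $\Rae$-definable sets, on each of which the system has a fundamental matrix
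\[
A\cdot\diag(e^{i\varphi_1},\dots,e^{i\varphi_p})
\]
with $A$ definable in $\Rh$. Consequently, every solution on a subanalytic set $X$ equals $\sum_{j=1}^p a_je^{i\varphi_j}$ for some $\Rh$-definable maps $a_j:X\to\CC^p$.
\end{theorem}

\begin{theorem}[Exact Stationary Phase]\label{thm:phase}
Let $D\subset\RR^{m+n}$ be semialgebraic, let $E\subset\RR^m$ be its projection, and let $g,h:D\to\CC$ be semialgebraic. Suppose that $|ge^h|\le G$, where $G$ is semialgebraic and $G(x,\cdot)$ is integrable on $D_x$ for each $x\in E$. Then there are finitely many real constructible functions $\varphi_j$ and $\Rh$-definable functions $a_j$ such that
\[
\int_{D_x}g(x,y)e^{h(x,y)}\,dy=\sum_j a_j(x)e^{i\varphi_j(x)}\qquad\text{for all }x\in E.
\]
\end{theorem}

In particular, Theorem \ref{thm:phase} applies to the Fourier transform of any integrable semialgebraic function, jointly in the frequency and in any parameters. The critical points of $h$ may be degenerate, nonisolated or complex, and they may collide as $x$ varies.

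Section \ref{s:cor} derives Theorem \ref{thm:phase} and a B\'ezout-type bound from Theorem \ref{thm:hol}. Section \ref{s:amp} defines the amplitudes. Sections \ref{s:rays} and \ref{s:exp} continue them to complex domains adapted to a given hierarchy of large quantities. Section \ref{s:sep} shows that a real function with such a continuation is either zero or has a leading term. Sections \ref{s:imp} and \ref{s:mono} use this to solve equations, and Section \ref{s:proof} proves Theorem \ref{thm:hol}. Section \ref{s:counter} gives the counterexample for subanalytic data.

\section{Consequences of the Preparation Theorem}\label{s:cor}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
Write $I(x)$ for the integral, and use induction on $\dim E$. By Kaiser's description of semialgebraic integrals \cite{Kai}, the function $x\mapsto\int G(x,y)\,dy$ is continuous on each member of a finite semialgebraic partition of $E$. So after cell decomposition, coordinate projection and a semialgebraic change of the variable $y$, we may assume the following: $E$ is open, this function is continuous, $D$ is an open cell with fibers in $(0,1)^n$, and $g,h,G$ are analytic. Then $u=1_Dge^h$ is locally integrable on $E\times\RR^n$, and $I$ is continuous by the generalized dominated convergence theorem.

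Choose a real polynomial $P\neq0$ that vanishes on the boundary of $D$ and on the singularities of the algebraic functions $g$ and $h$. The distribution $u$ is the value at $\lambda=0$ of $|P|^{2\lambda}u$, so it is holonomic by Bernstein's theorem \cite{Ber}. Its integral $I$ along the bounded fibers is therefore holonomic too. Thus, off an algebraic hypersurface, $I$ is a component of a solution of a rational system. Apply Theorem \ref{thm:hol} there, and the induction hypothesis on the hypersurface.
\end{proof}

\begin{corollary}\label{cor:bezout}
Let $X$ be a subanalytic set of dimension $d$. Let the components of $F:X\to\CC^k$ be functions as in Theorems \ref{thm:hol} and \ref{thm:phase}, and let $\varphi$ be the tuple of all their phases. For each $\Rh$-definable family $(S_b)$ of subsets of $X\times\CC^k$ there is a constant $C$ such that, for all $b$ and all $T\ge1$, the set
\[
\{x\in X:\ |\varphi(x)|\le T,\ (x,F(x))\in S_b\}
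\]
has at most $CT^d$ connected components.
\end{corollary}

\begin{proof}
The definable set $\varphi(X)$ has dimension at most $d$, so its part of norm at most $T$ meets $O(T^d)$ unit lattice cubes. Over the cube with corner $\nu$ we have $e^{i\varphi_j}=e^{i\nu_j}e^{i(\varphi_j-\nu_j)}$, where the second factor is a restricted analytic function of $\varphi_j-\nu_j$. Regard $\nu_j$ and $e^{i\nu_j}$ as independent parameters. The parts of our set over the various cubes then belong to one definable family, so they have boundedly many components.
\end{proof}

The exponent $d$ is attained by $\sin x_1=\dots=\sin x_d=0$. The proof also shows that $F$ is definable on every definable set on which its phases are bounded.

\section{Amplitudes Near the Polar Divisor}\label{s:amp}

We first recall the local theory. By Kedlaya \cite{Ked} and Mochizuki \cite{Moc}, the set $\CC^n\setminus Z(\Omega)$ has a smooth compactification on which the system has a good formal structure. Thus each point has a neighborhood with a ramified cover by a polydisc, with coordinates $t$ and boundary $t_1\cdots t_l=0$, on which the system is formally isomorphic to one with fundamental matrix
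\[
Y_0=\bigoplus_j e^{q_j}\,t_1^{L_{j1}}\cdots t_l^{L_{jl}}.
\]
Here $L_{j1},\dots,L_{jl}$ are commuting constant matrices. For $j\neq k$, the function $q_j-q_k$ is a unit times $t^{-a_{jk}}$, where $a_{jk}\in\NN^l\setminus\{0\}$.

For $\theta\in\RR^l$, write $j<_\theta k$ if $e^{q_j-q_k}$ decays on a polysector about $\arg t=\theta$. The sectorial existence theorem (\cite[Lecture 12]{Sab}, \cite{Moc}) gives, on a small polysector about each $\theta$, a fundamental matrix $HY_0$ in which $H$ is asymptotic to the formal isomorphism. After multiplication by a monomial, all derivatives of $H$ are bounded. These fundamental matrices form a torsor under the following group of constant block matrices $C$:
\begin{itemize}
\item the diagonal blocks are identities;
\item for $j\ne k$, we have $C_{jk}=0$ unless $j<_\theta k$;
\item $C_{jk}$ intertwines the monodromies of the two blocks about $t_\nu=0$, for each $\nu\notin\supp a_{jk}$.
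\end{itemize}

The set of all block indices is a \emph{cluster}. If a cluster $I$ has more than one element, the $a_{jk}$ with $j,k\in I$ have a largest member $a_I$. The classes of the equivalence relation ``$j=k$ or $a_{jk}\ne a_I$'' on $I$ are again called clusters. We disregard clusters with one element.

\begin{lemma}\label{lem:adapted}
Fix $\theta_0$ and a sign $\pm$. Let $\A$ be a set of clusters that contains the subclusters of each of its members. On the region
\begin{equation}\label{eq:slab}
\mp\langle a_I,\theta-\theta_0\rangle\in[-\pi/8,\,5\pi/8]\qquad\text{for all }I\in\A,
\end{equation}
there is a locally nonempty class of matrices $H$, called $\A$-adapted, with these properties.
\begin{enumerate}
\item Two of them differ by a matrix $C$ with $C_{jk}=0$ whenever $j\ne k$ lie in a common member of $\A$.
\item The class decreases as $\A$ increases.
\item The class is $2\pi$-periodic in $\theta_\nu$ if $\nu\notin\supp a_I$ for all $I\in\A$.
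\end{enumerate}
\end{lemma}

\begin{proof}
Enlarge the interval in \eqref{eq:slab} to one of length $\pi$ with generic endpoints, and treat the clusters in increasing order. Suppose the proper subclusters of $I$ have been treated. Consider the convex region defined by $I$ and its subclusters. The function $\mp\langle a_I,\theta-\theta_0\rangle$ maps it onto the whole interval, as one sees on the line $\theta_0+\RR(1,\dots,1)$.

On this region, the $I\times I$ parts of the remaining transition matrices define a Stokes structure of a single level. Its order depends only on $\langle a_I,\theta\rangle$, so it is pulled back from the interval. Such a structure has a unique splitting on an interval of length $\pi$ with generic endpoints \cite{BJL}, \cite{Sab}. By uniqueness, this splitting commutes with the monodromies in the variables outside $\supp a_I$. We require $H$ to induce it. Disjoint clusters impose independent conditions.
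\end{proof}

When $\A$ contains all clusters, there is exactly one adapted matrix for each sign. Call these $H^+$ and $H^-$. Then $H^-Y_0=H^+Y_0S$, where $S$ lies in the unipotent group $U$ of all matrices with the pattern $<_{\theta_0}$.

Fix a small closed polysector $\Sigma$ about $\theta_0$, with the divisor removed. Decompose each block into joint generalized eigenspaces of the $L_{j\nu}$. On $\Sigma$ we then have $Y_0=B\diag(e^{i\varphi_1},\dots,e^{i\varphi_p})$. The two factors commute, $B$ is definable in $\Rae$, and each phase has the form
\[
\Im q_j+\sum_\nu(\Im\alpha_\nu)\log|t_\nu|,
\]
with $\alpha_\nu$ an eigenvalue of $L_{j\nu}$.

Partition $\Sigma$ into \emph{pieces} on which the ordering of $\varphi_1,\dots,\varphi_p$ is constant. A total order on the basis divides the roots of $U$ into two sets closed under addition, and $U$ is the product of the two corresponding subgroups. So on each piece we can write $S=S_+S_-^{-1}$, where the $(j,k)$ entry of $S_\pm$ vanishes unless $\pm(\varphi_j-\varphi_k)\ge0$.

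\begin{definition}
The \emph{amplitude} on the piece is
\begin{equation}\label{eq:amp}
H^\flat=H^+\cdot Y_0S_+Y_0^{-1}=H^-\cdot Y_0S_-Y_0^{-1}.
\end{equation}
\end{definition}

Thus $H^\flat Y_0$ is a fundamental matrix. Using the first formula for $H^\flat$ and the second for its conjugate gives the property that we need.
\begin{equation}\label{eq:positive}
\parbox{4.9in}{The real and imaginary parts of $H^\flat$ are polynomials in the entries of $H^+$ and $\overline{H^-}$, in $\Rae$-definable functions, and in those functions $e^{i(\varphi_j-\varphi_k)}$ for which $\varphi_j\ge\varphi_k$ on the piece.}
\end{equation}

\section{Scales and Rays}\label{s:rays}

A real vector or linear form is \emph{positive} if its last nonzero coefficient is positive.

\begin{definition}
A \emph{scale} consists of variables $z_1,\dots,z_r$, called \emph{levels}, and a tuple of small variables $w$. Each level is either \emph{free} or \emph{bound}. A bound level satisfies a relation
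\[
\log z_j=L_j(z_1,\dots,z_{j-1})+c_j+w_j,
\]
with $c_j\in\RR$ and $L_j$ linear. We require $L_j$ to be positive, and $L_{j'}-L_j$ to be positive for bound $j<j'$. The \emph{real germ} of the scale consists of the real points satisfying these relations, with $w\to0$, $z_1\to\infty$ and $z_{j+1}/z_j\to\infty$.

Put $m_j=e^{-z_j}$. A \emph{monomial} is $m^\beta$ with $\beta\in\RR^r$. Its \emph{level} is the last $j$ with $\beta_j\ne0$.
\end{definition}

We sweep out the real germ by curves with parameter $\sigma$, called \emph{rays}. Put $z_0=e^\sigma$ and $g_j=\log z_j-\log z_{j-1}$. We prescribe $g_j$ for each free $j$, in increasing order.

Let $P=Ae^\sigma$, where $A\ge1$ is a constant. Call $j$ \emph{confined} if there is a bound index above $j$ and, for the first such index $j'$, the form $L_{j'}$ involves only $z_1,\dots,z_{j-1}$. If $j$ is not confined, set $g_j=P$. If $j$ is confined, put
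\[
T=\log z_{j'}-\log z_{j-1},\qquad Q=\sqrt T,\qquad B=(P^{-1}+Q^{-1})^{-1},
\]
and let $g_j$ be one of
\begin{equation}\label{eq:gap}
B,\qquad T-B,\qquad Q/2+\tau(T-Q)\quad(0\le\tau\le1).
\end{equation}
These choices, and the constants $A$ and $\tau$ for each $j$, are the \emph{ray parameters}. Every point far out in the real germ lies on a ray at a large value of $\sigma$. Indeed, choose $\sigma$ so that $e^\sigma$ is smaller than all the $g_j$, and solve for $A$ or $\tau$.

We extend these formulas to the tube
\[
D_0=\{(\sigma,w):\ \Re\sigma\ge\sigma_0,\ 0\le\Im\sigma\le1,\ |w|\le\rho,\ |\Im w|\le\rho\Im\sigma\}.
\]
Arguments are always continued from the real points. For a constant $\kappa\ge1$ put $\zeta_j=z_je^{-\kappa/\sigma}$, and define
\begin{align*}
D_j&=\{(\sigma,w)\in D_{j-1}:\ \arg\zeta_j\le\pi/2\},\\
V_j(\epsilon)&=\{(\sigma,w)\in D_j:\ \arg\zeta_j\ge\pi/2-\epsilon\Im\sigma\},\\
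\Omega_j(\epsilon)&=(D_j\setminus D_{j+1})\cup V_{j+1}(\epsilon),\qquad\Omega_r=D_r .
\end{align*}
An estimate ``on $V_j$'' or ``on $\Omega_j$'' holds for some $\epsilon>0$. All estimates are for large $\Re\sigma$, and they are uniform in the ray parameters unless we say otherwise.

Let $\Lambda_k(x)$ be the product of the first $k$ iterated logarithms of $x$. Call a function $g$ with values in the first quadrant \emph{admissible} if, for some $c>0$, some $k$, and every $\delta>0$,
\begin{equation}\label{eq:adm}
e^{c\Re\sigma}\le|g|\lesssim(\Re g)^{1+\delta},\qquad
\Im\sigma\lesssim\arg g\lesssim\Lambda_k(|g|)\Im\sigma .
\end{equation}

\begin{lemma}\label{lem:rays}
The following hold for $1\le j\le r$.
\begin{enumerate}
\item The function $g_j$ is admissible on $D_{j-1}$, and $z_j$ is admissible on $D_j$.
\item On $D_j$ we have $\Re z_{j-1}=o(\Re z_j)$ and $\Im z_{j-1}=o(\Im z_j)$.
\item If $j>i$ is bound and $L_j$ involves only $z_1,\dots,z_i$, then $|z_j|\ge|z_{i+1}|$ on $D_i$.
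\item For all large $\sigma_0$ and all $K$ there is $\sigma_1$ such that, for each choice of the ray parameters,
\[
\inf_{D_{j-1}\cap\{\Re\sigma\ge\sigma_1\}}|z_j|\ \ge\ \Big(\sup_{D_{j-1}\cap\{\Re\sigma=\sigma_0\}}|z_j|\Big)^K .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Use induction on $j$. Consider a positive linear form with last index $k<j$, plus a real affine function of $w$. Its real and imaginary parts are asymptotic to a positive multiple of those of $z_k$, so it is admissible. The same holds after subtracting $\log z_k$. This handles $T$, and $g_j$ for bound $j$, unless $j-1$ is confined. In that case the function in question is the previous $T$ minus $g_{j-1}$. So it suffices to show that, for admissible $T$, the functions \eqref{eq:gap} and their differences from $T$ are admissible.

The function $Q$ is admissible, and
\[
|B|\asymp\min(|P|,|Q|),\qquad \arg B\asymp\frac{|Q|\arg P+|P|\arg Q}{|P|+|Q|}.
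\]
Since $\Lambda_k(x)/x$ decreases and $\arg B\le1$, the function $B$ is admissible. An admissible function of size $O(|Q|)$ has real and imaginary parts negligible against those of $T$. Hence $T-B$ and $T-Q$ are admissible. The third function in \eqref{eq:gap} and its difference from $T$ are nonnegative combinations of $Q$ and $T-Q$, of modulus at least $|Q|/2$. So they are admissible too.

Summing the $g$'s gives $\arg z_j\lesssim|\log z_j|\,\Lambda_k(|\log z_j|)\Im\sigma$. On $D_j$ we also have $\cos\arg z_j\gtrsim\Im\sigma/|\sigma|^2$. These two bounds give $\Re z_j\gtrsim|z_j|/(\log|z_j|)^3$, and (1) follows. For (2), use
\[
\Re z_{j-1}\le|z_j|e^{-\Re g_j}(\cos\arg z_j+\Im g_j),\qquad
e^{-\Re g_j}\Im g_j=o(\Im\sigma/|\sigma|^2),
\]
and $\arg z_{j-1}\le\arg z_j$.

In (3), the difference $\log z_j-\log z_{i+1}$ is a sum of functions just shown to be admissible on $D_i$. For (4), the same induction shows that the infimum of $\Re g_j$ over $\Re\sigma\ge\sigma_1$ exceeds any prescribed multiple of the supremum of $|g_j|$ over $\Re\sigma=\sigma_0$. Indeed, this holds for $P$ and passes through each operation above.
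\end{proof}

On $D_i$, define
\[
E_i=|z_{i+1}|\Im\sigma+1_{D_{i+1}}\Re z_{i+1}\quad(i<r),\qquad E_r=+\infty .
\]
Errors of size $e^{-cE_i}$ will be negligible on $D_i$. The lemma and its proof give
\begin{equation}\label{eq:E}
\begin{aligned}
&E_i\gtrsim|z_{i+1}|^{1/2}\quad\text{and}\quad\Re z_i=o(E_i)&&\text{on }D_i,\\
&1/\Im\sigma\lesssim(\log|z_i|)^2\quad\text{and}\quad\Re z_i\lesssim\epsilon E_{i-1}&&\text{on }V_i(\epsilon),\\
&\Re z_i\gtrsim\epsilon E_{i-1}&&\text{on }D_i\setminus V_i(\epsilon).
\end{aligned}
\end{equation}
Since $\Im\sigma=o(\Im g_{i+1})$, the set $V_i$ is disjoint from $D_{i+1}$.

\section{One-Sided Expansions}\label{s:exp}

For a ring $B$, let $B((m))$ be the ring of series $\sum b_\alpha m^\alpha$ with real exponents, only finitely many of which lie below any given bound. Write $B((m_{i+1},\dots,m_r))$ for $B((m_{i+1}))\cdots((m_r))$. The indices of such a series are well ordered by positivity of differences. Series with only positive indices can be substituted into formal power series.

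We shall work on subsets of the scale, called charts, on which $w$ is a function of $\sigma$, the ray parameters, and new small variables $v=(v_1,\dots,v_s)$. On the \emph{initial chart} we have $v=w$, and the reader may keep this case in mind at first.

\begin{definition}
For $i\ge1$, let $\M_i$ be the ring of smooth functions $f(\sigma,v)$ on some $\Omega_i(\epsilon)$, depending also on the ray parameters, such that
\[
\partial^\alpha f=O(e^{C\Re z_i}),\qquad\partial^\alpha\db f=O(e^{-cE_i})
\]
for each derivative $\partial^\alpha$. Let $\M_0$ be the ring of holomorphic functions of $v$. A function is \emph{flat on $V_i$} if for every $N$ it is $O(e^{-N\Re z_i})$ on some $V_i(\epsilon)$.

An \emph{expansion} $F$ is a sequence of series $F_i\in\M_i((m_{i+1},\dots,m_r))$, for $0\le i\le r$, such that for each $i\ge1$,
\begin{equation}\label{eq:match}
F_i\equiv F_{i-1}\big|_{m_i=e^{-z_i}}\qquad\text{on }V_i .
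\end{equation}
This congruence is coefficientwise and modulo flat functions, with infinite sums read asymptotically. Its \emph{function} is $F_r$, and its \emph{formal series} is $\widehat F=F_0$. It is \emph{real} if $F_r$ extends holomorphically across the real points and is real there.
\end{definition}

The constants $C,c,\epsilon,\sigma_0$ may depend on the coefficient and on the derivative, but $\rho$ and $\kappa$ may not. We may decrease $\rho$ and increase $\kappa$ finitely many times. After doing so, each point of $V_i$ is the center of a ball of radius $|z_i|^{-C}$ inside the previous $V_i$. By interpolation, the derivatives of a flat member of $\M_i$ or $\M_{i-1}$ are then flat, and \eqref{eq:match} may be differentiated. By \eqref{eq:E}, both $e^{-cE_i}$ and $e^{-cE_{i-1}}$ are flat on $V_i$. Expansions form a ring.

\begin{definition}
A \emph{chart} consists of a tube in the variables $(\sigma,v)$ and the following data.
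\begin{enumerate}
\item For $0\le i\le r$, a smooth map $w=\iota^i(\sigma,v)$ from $D_i$ into the tube of the scale. It is real at real points, has bounded first derivatives, and satisfies $\db\iota^i=O(e^{-cE_i})$. The difference $\iota^i-\iota^{i-1}$ vanishes off $V_i$ and is $O(e^{-c\Re z_i})$ on $V_i$.
\item A real expansion $(\iota_i)$ with no negative indices, whose constant coefficient on $\Omega_i$ is $\iota^i$.
\end{enumerate}
The domains are pulled back by $\iota^0$. In \eqref{eq:match}, $z_i$ means the series obtained by substituting $\iota_i$ into $z_i(\sigma,w)$ by Taylor's formula.
\end{definition}

Replacing $\iota^0$ by $\iota^i$ changes $\arg\zeta_j$, for $j\le i+1$, by $o(\Im\sigma/|\sigma|^2)$. So after increasing $\kappa$ and decreasing $\epsilon$, we may compute on $D_i$ with either map.

\begin{definition}
The ring of \emph{terms} of a scale is generated by the following functions.
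\begin{enumerate}
\item The monomials, and the convergent power series in $w$.
\item The functions $e^{i\omega}$, where $\omega$ is a positive linear form in the bound levels.
\item The entries of $H^+(t)$ and $\overline{H^-(t)}$ and of their derivatives, for any system and any polysector $\Sigma$. Here $t$ takes values near $\Sigma$ and is given by
\[
t_\nu=m^{\beta_\nu}e^{c_\nu+w'_\nu+iw''_\nu}\quad(\nu\le l),\qquad t_\nu=c_\nu+w'_\nu+iw''_\nu\quad(\nu>l),
\]
where $c_\nu\in\CC$, each $\beta_\nu$ is positive or zero, and $w'_\nu,w''_\nu$ are among the $w$. We require each nonzero form $\sum_\nu a_{I,\nu}\,\beta_\nu\cdot z$ to be $L_{j(I)}$ for some bound index $j(I)$.
\end{enumerate}
\end{definition}

Bound levels are terms. Hence the terms are closed under differentiation in $w$ with the free levels held fixed.

\begin{lemma}\label{lem:terms}
Every term is the function of an expansion on the initial chart. Its formal series is obtained by replacing each $e^{i\omega}$ by $0$ and the other generators by their Taylor series.
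\end{lemma}

\begin{proof}
For $m^\beta$, take $F_i=\prod_{j\le i}e^{-\beta_jz_j}\prod_{j>i}m_j^{\beta_j}$. If $\omega$ has last index $k$, then $e^{i\omega}$ is bounded on $D_k$ and is $O(e^{-c|z_k|})$ on $V_k$. So take $F_i=e^{i\omega}$ for $i\ge k$, and $F_i=0$ for $i<k$. This is where the sign of the frequency matters.

Consider $H^+$ and fix $i$. Let $\A_i$ consist of all clusters except those with $j(I)>i$. Say that $t_\nu$ \emph{vanishes} if $m^{\beta_\nu}$ has level greater than $i$. No such variable occurs in $a_I$ for $I\in\A_i$. On $D_i$ we have $0\le\Im L_{j(I)}\le\pi/2+o(1)$ whenever $j(I)\le i$. As $\Sigma$ is small, $\arg t$ therefore satisfies \eqref{eq:slab}. Since each $\Im(\beta_\nu\cdot z)$ is nonnegative, the angles occurring in \eqref{eq:slab} are bounded. The other angles matter only modulo $2\pi$.

So finitely many $\A_i$-adapted matrices cover all the angles that occur. Expand each of them in the vanishing variables, and patch the coefficients by a partition of unity in the remaining angles. This defines $F_i$.

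By Lemma \ref{lem:adapted}(1), two adapted matrices differ by terms containing a decaying factor $e^{q_j-q_k}$, where the smallest cluster $I$ containing $j,k$ is not in $\A_i$. If $a_I$ involves a vanishing variable, such a term has zero expansion. Otherwise its coefficients are $O(e^{-c|z_{j(I)}|})$, and hence $O(e^{-cE_i})$ by Lemma \ref{lem:rays}(3). Thus the coefficients of $F_i$ lie in $\M_i$, and they are independent of the choices up to $O(e^{-cE_i})$.

An $\A_i$-adapted matrix is also $\A_{i-1}$-adapted. So Taylor's formula in the variables of level $i$ gives \eqref{eq:match}. The same argument applies to derivatives. It applies to $\overline{H^-}$ as well, because conjugation reverses the angles.
\end{proof}

\section{Leading Terms of Real Expansions}\label{s:sep}

\begin{theorem}\label{thm:sep}
Let $F$ be a real expansion on a chart. If $\widehat F=0$, then $F_r=0$. Otherwise, let $c(v)m^\gamma$ be the first term of $\widehat F$. Then, at real points,
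\[
F_r=m^\gamma\big(c(v)+o(1)\big)\qquad\text{uniformly as }\sigma\to\infty .
\]
Moreover, deleting all coefficients with negative index from $m^{-\gamma}F$ leaves an expansion.
\end{theorem}

For the proof, call a sequence $u_j\in\M_j$, for $i\le j\le r$, a \emph{chain} if $u_r$ is real and $u_j-u_{j-1}=O(e^{-c\Re z_j})$ on $V_j$ for each $j>i$. We glue a chain by setting
\[
u^r=u_r,\qquad u^{j-1}=\chi_ju^j+(1-\chi_j)u_{j-1}.
\]
Here $\chi_j$ is a smooth function of $(\pi/2-\arg\zeta_j)/\Im\sigma$, equal to $0$ below $\epsilon/2$ and to $1$ above $\epsilon$. By \eqref{eq:E}, the function $u^j$ is defined on all of $D_j$, and $\db u^j=O(e^{-cE_j})$.

After decreasing $\rho$, every point of the tube lies on a \emph{slice} $v=v_0+v_1\tanh(\sigma-\sigma_1)$, with $v_0,v_1,\sigma_1$ real, that stays in the original tube. On a slice, we extend $u^j$ and $\iota^j$ to $\Im\sigma<0$ by reflection. This is where reality is used.

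We shall apply the maximum principle in the following form. Suppose that $f$ is bounded and continuous on a closed subset of a half-strip, that $|f|\le M$ on the boundary, and that $|\db f|\le M|\sigma|^{-2}$ inside. Then $|f|\lesssim M$. To see this, subtract the Cauchy transform of $\db f$.

\begin{lemma}\label{lem:chain}
Let $(u_j)_{j\ge i}$ be a chain with $i\ge1$.
\begin{enumerate}
\item If $b\ge0$ and $u_i=O(e^{-b\Re z_i})$ on $V_i$, then $u^i=O(e^{-b\Re z_i})$ on $D_i$.
\item Suppose $u_i$ is flat on $V_i$. If $i<r$, then $u_i=O(e^{-cE_i})$ on $V_{i+1}$. If $i=r$, then $u_r=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work on a slice, write $u=u^i$, and evaluate all levels at $\iota^i$. Each weight used below has modulus at most $e^{cE_i}$, with $c$ as small as we like. By \eqref{eq:E}, the required bound on $\db$ then holds.

(1) First assume that $u=O(e^{C\Re z_i})$ on $D_i$. On the region $|\arg(\zeta_ie^{\epsilon\sigma})|\le\pi/2$, whose lateral boundary lies in $V_i(\epsilon)$, consider
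\[
u\cdot\exp\big(bz_i-K/z_i-\delta\,\zeta_ie^{\epsilon\sigma/2}\big),\qquad K=(C+b)\sup_{\Re\sigma=\sigma_0}|z_i|^2 .
\]
For $\delta>0$ this is bounded, since $\Re z_i=o(\Re(\zeta_ie^{\epsilon\sigma/2}))$ on the region. It is uniformly bounded on the lateral boundary by hypothesis, and on $\Re\sigma=\sigma_0$ by the choice of $K$. Apply the maximum principle and let $\delta\to0$. By Lemma \ref{lem:rays}(4), $K/z_i$ is bounded for large $\Re\sigma$, and the assertion follows.

The same argument works with $-Cz_{i-1}$ in place of $bz_i$. Thus descending induction along the chain, starting from $u^r=u_r$, justifies the initial assumption.

(2) By (1), $u$ is uniformly bounded on $D_i$. Say that $u$ \emph{beats} a function $y$ if, for every $N$, we have $u=O(e^{-Ny})$ on the real axis of the slice. No uniformity is required in this definition. By (1), $u$ beats $\zeta_i$.

Suppose that $i<r$. Put $Z=\zeta_{i+1}$ and $g=g_{i+1}$, so that $Z=\zeta_ie^g$, and let $Z_0$ be the supremum of $|Z|$ on $\Re\sigma=\sigma_0$. Write $\mathbf H(y)$ for the part of $D_i$ where $|\arg y|\le\pi/2$. We use pairs $(y,y')$ that satisfy, on the upper half of $\mathbf H(y)$,
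\begin{equation}\label{eq:pair}
\begin{gathered}
\arg\zeta_i\le\arg y\le\arg y'\le\min(\arg Z,\ \arg y+\pi/4),\\
|y'|\lesssim|Z|,\qquad|y'|\arg(Z/y)\lesssim|Z|\Im\sigma .
\end{gathered}
\end{equation}
For $N>0$ put $Y_N=(1/y'+1/(Ny))^{-1}$. We claim that if $u$ beats $y$, then
\begin{equation}\label{eq:step}
|u|\lesssim\exp(CZ_0-c\Re Y_N)\qquad\text{on }\mathbf H(y),
\end{equation}
with constants independent of $N$ and of the slice.

Indeed, $\arg Y_N$ lies between $\arg y$ and $\arg y'$, and $|Y_N|\le\min(|y'|,N|y|)$. Hence $\Re Y_N\le|y'|\cos\arg y\lesssim E_i$, and $\Re Y_N\le0$ on the lateral boundary. So $ue^{cY_N}$ is bounded on the boundary of the upper half of $\mathbf H(y)$. Multiplying by $\exp(-\delta(e^{-i\pi/4}y)^{3/2})$ and letting $\delta\to0$ shows that it is bounded inside. The maximum principle on all of $\mathbf H(y)$ now gives \eqref{eq:step}. Letting $N\to\infty$, we get $|u|\lesssim e^{CZ_0-cy'}$ on the real axis.

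First apply this to $y_n=\zeta_i(1+G/n)^n$, where $G=3g/4$ and $y_0=\zeta_i$. The derivative of $\arg y_n$ with respect to $n$ lies in $[0,\pi/2]$. On $\mathbf H(y_n)$ we have $|y_{n+1/2}|\lesssim|\zeta_i|e^{\Re G}$, uniformly in $n$. For $n\le4$ this follows from \eqref{eq:adm}. For $n\ge4$ it follows from $\arg(1+G/n)\le\pi/(2n)$.

So the pairs $(y_n,y_{n+1/2})$ satisfy \eqref{eq:pair} uniformly. If $u$ beats $y_n$, it therefore beats $y_{n+1/4}$. Induction on $n$, followed by $n\to\infty$, gives $|u|\lesssim\exp(CZ_0-cZe^{-g/4})$ on the real axis. Thus $u$ beats $Ze^{-g/3}$.

Next put $\gamma_0=g$ and $\gamma_{j+1}=\log\gamma_j$. With $k$ as in \eqref{eq:adm}, we have $\arg\gamma_j\lesssim|\gamma_{j+1}|\cdots|\gamma_k|\Im\sigma$. So \eqref{eq:pair} holds for each of the pairs
\[
(Ze^{-g/3},\,Z\gamma_0^{-2}),\qquad(Z\gamma_j^{-3},\,Z\gamma_{j+1}^{-2})\quad(0\le j<k),\qquad(Z\gamma_k^{-3}e^{-\sigma},\,Z).
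\]
Apply the claim to these pairs in turn. For the last pair, at a given point of $V_{i+1}$, take $N=|Z/y|$. Then $|Y_N|\ge|Z|/2$ and $\arg Y_N\le\pi/2-\Im\sigma/2$, so $\Re Y_N\gtrsim E_i$. By Lemma \ref{lem:rays}(4), $Z_0=o(E_i)$. Thus \eqref{eq:step} is the required estimate.

If $i=r$, the proof of the claim, with $N\zeta_r$ in place of $cY_N$, gives $|u|\lesssim e^{N(C-\zeta_r)}$ on the real axis for all $N$. So $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sep}]
Write $F_\nu$ for the coefficient of $F_i$ with index $\nu=(\nu_{i+1},\dots,\nu_r)$, and $\nu^j$ for the tail $(\nu_{j+1},\dots,\nu_r)$. Say that $\mu$ \emph{precedes} $\nu$ if $\nu$ is a proper tail of $\mu$, or if $\mu^j<\nu^j$ for some $j$. This well orders the indices that occur, together with their tails.

We claim that if no index of $\widehat F$ precedes or equals $\nu$, then $F_\nu$ is flat on $V_{i+1}$, or is zero if $i=r$. This is trivial for $i=0$. For $i\ge1$, assume it for all preceding indices.

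Take the coefficient with index $\nu^j$ in \eqref{eq:match} on $V_j$. The series $z_j$ has no negative indices, so the right side involves only coefficients $F_{(b,\mu)}$ with $\mu\le\nu^j$. Those preceding $\nu$ are flat. Therefore
\[
F_{\nu^j}=e^{-\nu_jz_j}\big(F_{\nu^{j-1}}+O(e^{-c\Re z_j})\big)\quad\text{on }V_j\qquad(j>i),
\]
and $F_\nu$ is flat on $V_i$. So the functions
\[
u_j=F_{\nu^j}\exp\Big(\sum_{i<k\le j}\nu_kz_k(\sigma,\iota^j)\Big)
\]
form a chain, and Lemma \ref{lem:chain}(2) proves the claim.

If $\widehat F=0$, the claim for $i=r$ gives $F_r=0$. Otherwise, multiply by $m^{-\gamma}$ to assume that $\gamma=0$. The claim shows that all coefficients with negative index contribute flat functions to \eqref{eq:match}, so they may be deleted. The constant coefficients $u_j$ then form a chain with $u_0=c(v)$. This chain has $u_1=c(v)+O(e^{-c\Re z_1})$ on $V_1$, so $u^1$ is bounded by Lemma \ref{lem:chain}(1).

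On a slice with constant real $v$, the function $u^0$ is thus bounded, with rapidly decreasing $\db$. It equals $c(v)$ near the upper edge of the strip and $\overline{c(v)}$ near the lower edge. Subtracting a Cauchy transform that tends to $0$, and applying Lindel\"of's theorem, shows that $c(v)$ is real. Hence $(u_j-c)$ is a chain too, and Lemma \ref{lem:chain}(1) gives $u^1-c=O(e^{-c\Re z_1})$ on $D_1$.
\end{proof}

The first derivatives of the $u_j-c$ also form chains, so the last estimate applies to them as well. On $V_j$ the gradient of $\chi_j$ is $O(|z_j|^C)$. Consequently, for each $i$,
\begin{equation}\label{eq:C1}
u^i-c\to0\quad\text{in }C^1(D_i),\text{ uniformly as }\Re\sigma\to\infty .
\end{equation}

\section{Implicit Functions}\label{s:imp}

\begin{proposition}\label{prop:imp}
Let $F$ be a real expansion whose formal series begins with $c(v)m^\gamma$, where $c(0)=0$ and $\partial c/\partial v_s(0)\ne0$. Then the equation $F_r=0$ defines a chart with coordinates $v'=(v_1,\dots,v_{s-1})$. Every expansion restricts to this chart. Its new formal series is obtained by substituting the formal solution $v_s$ of $\widehat F=0$.
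\end{proposition}

\begin{proof}
By Theorem \ref{thm:sep}, we may assume that $\gamma=0$, that $F$ has no negative indices, and that $\partial c/\partial v_s(0)=1$. Let $u^i$ be its glued constant coefficients. Since $u^0-c$ is real at real points, \eqref{eq:C1} gives $\Im(u^0-c)=o(\Im\sigma)$. So, when $v'$ lies in a smaller tube, the map $v_s\mapsto v_s-u^0$ is a contraction of the set
\[
\{|v_s|\le\rho,\ |\Im v_s|\le\rho\Im\sigma\}.
\]
Let $W^0(\sigma,v')$ be its fixed point.

On $D_i$, the difference $u^i-u^0$ vanishes off $V_i$ and is $O(e^{-c\Re z_i})$ on $V_i$. This is far smaller than the radius $|z_i|^{-C}$ available there. Hence $u^i=0$ has a unique solution $W^i$ near $W^0$, and $W^i-W^0$ satisfies the same estimate. Implicit differentiation and \eqref{eq:C1} show that $W^i$ has bounded first derivatives, that $\db W^i=O(e^{-cE_i})$, and that its restriction to $\Omega_i$ lies in $\M_i$. The maps $\iota^i(\sigma,v',W^i)$ give part (1) of the new chart.

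By the formal implicit function theorem, $F_i(W_i)=0$ has a unique solution $W_i$ equal to $W^i$ plus a series with positive indices. Here substitution means Taylor's formula at $W^i$. We restrict an expansion $G$ by taking the series $G_i(W_i)$. It remains to check \eqref{eq:match}.

On $V_i$, let $\mu$ be the series $e^{-z_i}$ evaluated at $W_i$, and put $W^*=W_{i-1}|_{m_i=\mu}$. The constant coefficient of $W^*$ is within $O(e^{-c\Re z_i})$ of $W^{i-1}$. Every derivative of a member of $\M_{i-1}$ is $e^{o(\Re z_i)}$, and its antiholomorphic derivatives are flat. So Taylor's theorem gives, for every $G$,
\begin{equation}\label{eq:taylor}
G_{i-1}(W^*)\big|_{m_i=\mu}\equiv\big(G_{i-1}(W_{i-1})\big)\big|_{m_i=\mu}.
\end{equation}
Now hold $\mu$ fixed, and consider the equation $F_{i-1}(v_s)|_{m_i=\mu}\equiv0$. It is solved by $W^*$, by \eqref{eq:taylor}, and by $W_i$, by \eqref{eq:match} for $F$. Its derivative in $v_s$ is invertible, so $W_i\equiv W^*$. Substituting $W_i$ into \eqref{eq:match} for $G$, and then using \eqref{eq:taylor}, gives the required congruence. Taking $G=\iota$ gives part (2) of the chart.
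\end{proof}

\section{Monomialization}\label{s:mono}

A leading term $c(v)m^\gamma$ with $c(0)=0$ does not determine the size of a function at a given point. We therefore refine the chart. Proposition \ref{prop:imp} only permits equations that come from real functions, so the usual reduction of order must be carried out inside a given ring.

\begin{definition}
A \emph{formal chart} consists of an $\RR$-algebra $R$, containing $v_1,\dots,v_s$ and the monomials, together with the following.
\begin{enumerate}
\item A homomorphism $f\mapsto\widehat f$ to $\CC[[v]]((m_1,\dots,m_r))$. If $\widehat f\neq0$, we write its first term as $\bar f(v)\,|f|$, where $|f|$ is a monomial. We call $f$ \emph{normal} if $\bar f(0)\ne0$. We call it \emph{regular} if $|f|=1$, $\bar f(0)=0$ and $d\bar f(0)\ne0$.
\item Derivations $X_1,\dots,X_s$ of $R$, which act on formal series as commuting operators
\[
X_j=\partial/\partial v_j+\sum_i d_{ij}\,m_i\,\partial/\partial m_i,
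\]
where $|d_{ij}|$ is bounded by a monomial of level less than $i$.
\item A homomorphism $\ev$ to an ordered field containing $\RR$. It sends the monomials to positive elements, and those with positive exponent to infinitesimals.
\end{enumerate}
The chart is \emph{centered} if $\ev f=\ev|f|\cdot(\bar f(0)+o(1))$ whenever $\widehat f\ne0$, and $\ev f=0$ whenever $\widehat f=0$. In a centered chart we invert all normal elements.
\end{definition}

Let $h$ be regular, say with $\partial\bar h/\partial v_s(0)\ne0$. A \emph{move} is a real linear change of $v$, or one of the following two operations.
\begin{enumerate}
\item[(a)] Suppose that $\ev h=(c+o(1))\ev\delta$, for some $c\in\RR$ and some monomial $\delta<1$. Replace $v_s$ by $v'_s=h/\delta-c$.
\item[(b)] Suppose that $\ev h=0$. Eliminate $v_s$ by the equation $h=0$.
\end{enumerate}
In both cases, we solve formally for $v_s$ and substitute.

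Let $X'_1,\dots,X'_s$ be the derivations dual to $(v_1,\dots,v_{s-1},h)$. The first $s-1$ of them serve in case (b). In case (a), we use the combinations of them that are dual to the new coordinates. These combinations have bounded coefficients, because $\delta\,X'_j\log\delta$ is small. So condition (2) is preserved. Moves do not increase $|f|$, and normal elements stay normal.

Call a formal chart \emph{stable} if it and all charts obtained from it by moves are centered, and if in each of them every regular element has a value that is either zero or comparable to the value of a monomial.

\begin{lemma}\label{lem:mono}
For each element $f$ of a stable chart, finitely many moves lead to a chart in which $\widehat f=0$ or $f$ is normal.
\end{lemma}

\begin{proof}
Use induction on $s$; the case $s=0$ is clear. We may assume that $|f|=1$ and that $\bar f(0,\dots,0,v_s)$ has finite order $d$. We use a second induction on $d$. Suppose $d\ge1$, so that $h=X_s^{d-1}f$ is regular. If $\ev h=0$, move (b) lowers $s$. Otherwise $\ev h\sim c\ev\delta$ with $c\ne0$. Let $\C_1$ be the result of move (a), and let $i$ be the level of $\delta$.

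Let $R'$ consist of the $g\in R$ with $|g|\le\delta^{-N}$ for some $N$. For $g\in R'$, put
\[
\Pi g=\sum_{k\ge0}\frac{(-h)^k}{k!}(X'_s)^kg .
\]
By condition (2), the $k$-th term is $O(\delta^{k-C})$ on $\C_1$. So the series converges $\delta$-adically, both formally and after evaluation. The map $\Pi$ is a homomorphism. It fixes $v_1,\dots,v_{s-1}$, kills $h$, and sends each monomial $n$ of level at most $i$ to $\tilde n=n(1+o(1))$.

Define a formal chart $\C'$ of dimension $s-1$, with ring $R'$, as follows. Its formal series are obtained by substituting the solution of $\widehat h=0$ and discarding all monomials of level greater than $i$. Its derivations are $X'_1,\dots,X'_{s-1}$. Its evaluation is $\ev'=\ev\circ\Pi$. This takes values in the $\delta$-adic completion of the ring of elements bounded by a power of $1/\ev\delta$, which is an ordered field.

We claim that any finite sequence of moves from $\C'$ to a chart $\C''$ can be lifted, in the following sense. Given $N$ and finitely many elements $g$ of $\C''$, there are moves from $\C_1$ that leave $v'_s$ untouched, and elements $g_N$ of the resulting chart, such that
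\begin{equation}\label{eq:lift}
\widehat{g_N}=\widehat g(v'',\tilde m)+O(\delta^N),\qquad\ev g_N=\ev'g+O(\ev\delta^N).
\end{equation}
The coordinates of that chart are the coordinates $v''$ of $\C''$, the coordinate $v'_s$, and possibly some idle ones.

For the empty sequence, take a partial sum of $\Pi g$. For a further move by a regular element $h''$, start from lifts of much higher accuracy $N'$.
\begin{itemize}
\item If the move is of type (a), with monomial $\delta''$, then $\delta''\cdot(h''/\delta'')_{N'}$ is regular and has the same first term as $h''$. Make the same move with this element.
\item If the move is of type (b), then $\ev h''_{N'}=O(\ev\delta^{N'})$. Make move (a) with $h''_{N'}$, with the monomial $\delta^{N'-1}$, and with constant $0$. This creates an idle coordinate.
\end{itemize}
In either case, the two formal implicit equations agree to order $N'-O(1)$ in $\delta$, and so do their solutions. Inverting a normal element also loses only a bounded power of $\delta$. This proves the claim.

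If $\widehat g\ne0$, then for large $N$ the series $\widehat{g_N}$ and $\widehat g$ have the same first term. If $\widehat g=0$, then $\ev g_N=O(\ev\delta^N)$ for all $N$. So \eqref{eq:lift} shows, one move at a time, that $\C'$ is stable.

By induction on $s$, moves from $\C'$ make each of $f,X_sf,\dots,X_s^df$ formally zero or normal. Lift these moves with $N=d+1$. Put $\theta=v_s-\Pi v_s$. Taylor's formula gives
\[
f=\sum_{j\le d}\frac{\Pi(X_s^jf)}{j!}\,\theta^j+O(\delta^{d+1}),\qquad
\theta=\delta\,(c+v'_s)\,\Pi(X'_sv_s)+O(\delta^2).
\]
Here $\Pi(X'_sv_s)$ and $\Pi(X_s^df)$ are units, and $\Pi(X_s^{d-1}f)=\Pi h=0$. So on the $v'_s$-axis, the new $\bar f$ is a nonzero polynomial in $c+v'_s$, of degree at most $d$, with no term of degree $d-1$. Since $c\ne0$, it is not a multiple of $(v'_s)^d$. Thus the order $d$ has dropped.
\end{proof}

\section{Proof of the Preparation Theorem}\label{s:proof}

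We use the following theorem of Lion \cite{Lion}, which rests on Wilkie's theorem of the complement \cite{Wil}. For each $m$, let $\F_m$ be an algebra of real analytic functions on $\RR^m$ that contains the polynomials. Suppose these algebras are closed under partial derivatives, reciprocals of nowhere vanishing members, and composition with affine maps. If every map in $(\F_m)^m$ has finitely many regular zeros, then the $\F_m$ generate an o-minimal structure.

\begin{proof}[Proof of Theorem \ref{thm:hol}]
Consider the algebra generated by the analytic $\Rae$-definable functions on $\RR^m$ and by the real and imaginary parts of all $H^\flat(t(x))$. Here $t$ is any analytic $\Rae$-definable map from $\RR^m$ into a piece. The differential system satisfied by $H^\flat$ shows that this algebra is closed under differentiation. Let $\F_m$ be its localization at the nowhere vanishing members.

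It suffices to verify Lion's hypothesis. Indeed, let $\Rh$ be the structure generated by the $\F_m$. By analytic cell decomposition \cite{DM}, it expands $\Rae$ and defines every amplitude. By compactness, the images of finitely many polysectors $\Sigma$ cover $\CC^n\setminus Z(\Omega)$. Composing $H^\flat B$ and the phases with subanalytic sections then gives the theorem.

Suppose that some $G\in(\F_m)^m$ has infinitely many regular zeros, and clear its denominators. Isolated points of an analytic set do not accumulate. So, in a saturated elementary extension ${}^*\RR$ of $\RR$ with all its relations, $G$ has a regular zero $x^*$ with an infinite coordinate.

\smallskip\noindent\emph{Step 1: a scale.}
Express $G$ by \eqref{eq:positive}. List the coordinates of $x^*$ and the values at $x^*$ of all the definable functions that occur. Include the moduli, arguments and coordinates of the maps $t$, and the numbers $e^{\varphi_j-\varphi_k}$ and $\exp|t^{-a_I}|$. By model completeness of $\Rae$ \cite{DM}, this list extends to a tuple $\xi$ that satisfies finitely many \emph{defining equations}, which imply that the listed entries are the values of these functions. Each defining equation is polynomial, or has the form $\xi_k=e^{\xi_j}$, or sets $\xi_k$ equal to an analytic germ at finite entries of $\xi$.

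Given infinite elements $z_j$ of distinct archimedean classes, any element of ${}^*\RR$ is a real linear form in the $z_j$ plus a finite element, after adjoining at most one new $z_j$. One sees this by subtracting leading parts. Apply it to each $\log|\xi_k|$ with $\xi_k\neq0$, and declare the resulting levels bound. Then apply it to the logarithms of these levels, and declare the new levels free.

We obtain a scale, and a point of its real germ at which $w$ is infinitesimal. Each nonzero $\xi_k$ is written as $\pm m^\beta e^{c+w}$, with $\beta$ supported on the bound levels. We also write each finite entry as $c+w$, and add this to the defining equations. All defining equations then become real terms. If $|t^{-a_I}|$ is infinite, it is comparable to a bound level, so the requirement in the definition of terms is met. If $\varphi_j-\varphi_k\ge0$ is infinite, it is a positive linear form in bound levels plus a finite element. Hence, wherever the defining equations hold, each component of $G$ equals a term.

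\smallskip\noindent\emph{Step 2: charts as formal charts.}
On a chart through our point, consider the terms that are real on its real germ. By Lemma \ref{lem:terms} and Proposition \ref{prop:imp}, they have real expansions. By Theorem \ref{thm:sep}, the formal series depends only on the function. Let $R$ be the ring of these functions, with the normal ones inverted, and let $\ev$ be evaluation at the point. The point lies on a ray at an infinite value of $\sigma$, so Theorem \ref{thm:sep} shows that $R$ is centered.

On the initial chart, let $X_j$ be $\partial/\partial w_j$ with the free levels held fixed. Condition (2) holds, because a bound level $z_i$ is a unit times a monomial of level less than $i$.

Proposition \ref{prop:imp} realizes move (b) directly. It realizes move (a) after we adjoin a variable $v'_s$ and impose $h=\delta(c+v'_s)$. The real germ of the new chart is the submanifold cut out by this equation, and it contains our point. The new derivations are real vector fields tangent to it, so they preserve the new ring $R$. Thus all charts reached by moves are centered.

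Suppose that a regular element $h$ has a nonzero value not comparable to a monomial. Adjoin one free level so that $\ev h=\pm m^\beta$. The earlier moves can be repeated on the larger scale, with the same formal series. Imposing $h=\pm m^\beta$ then lowers $s$. No move raises $s$, so after finitely many such steps we reach a stable chart.

\smallskip\noindent\emph{Step 3: the contradiction.}
An element that vanishes at our point cannot become normal. By Step 2, Lemma \ref{lem:mono} and Theorem \ref{thm:sep}, it therefore becomes identically zero on some chart through the point. Apply this first to the defining equations. On the resulting chart the components of $G$ are real terms, so we may apply it to them as well.

Now follow the ray through our point with $v$ fixed and $\sigma$ increasing. This gives a continuous internal path of zeros of $G$ starting at $x^*$. The path is not constant, because an infinite coordinate of $x^*$ is a unit times a large monomial, and so it is unbounded along the ray. But a regular zero is isolated. This contradiction completes the proof.
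\end{proof}

\section{A Counterexample for Subanalytic Amplitudes}\label{s:counter}

The results of \cite{CM1}, \cite{CM2} and \cite{CCMRS} allow subanalytic data. Theorem \ref{thm:phase} does not extend that far, even if the o-minimal structure may depend on the integral.

\begin{proposition}
There is an integrable subanalytic function $f:\RR\to\CC$ whose Fourier transform is not, on any half-line $(x_0,\infty)$, a finite sum $\sum a_je^{i\varphi_j}$ with all the $a_j$ and $\varphi_j$ definable in one o-minimal expansion of the real field.
\end{proposition}

\begin{proof}
The entire function $g(x)=\prod_{k\ge1}(1-x/2^k)^k=\sum g_nx^n$ has order zero. So
\[
f(y)=\int_0^\infty xe^{-x}g(x)e^{-ixy}\,dx=\sum_{n\ge0}\frac{(n+1)!\,g_n}{(1+iy)^{n+2}}
\]
is an entire function of $1/(1+iy)$. It is therefore subanalytic, and it is integrable. By Fourier inversion, $F(x)=\int f(y)e^{ixy}dy$ equals $2\pi xe^{-x}g(x)$ for $x>0$. Thus $F$ has a zero of order $k$ at $2^k$.

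Suppose that $F=\sum_{j=1}^Na_je^{i\varphi_j}$ near $+\infty$. After absorbing constants into the $a_j$, we may assume that the germs of the summands are linearly independent. The Wronskian of any subset of the summands is a definable germ times a factor of modulus one. So it is either eventually zero or eventually nowhere zero. A minimal subset with zero Wronskian would be linearly dependent. Hence the full Wronskian is eventually nonzero, and $F$ has no large zero of order $N$ or more. This is a contradiction.
\end{proof}

\end{document}
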